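# The inviscid limit for all time of viscoelastic flow over a no-slip wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider incompressible Hookean viscoelastic flow in the half-plane and the half-space, with the no-slip condition and viscosity $\nu\in[0,1]$. For compatible data that are small in an unweighted Sobolev norm, with a threshold independent of $\nu$, we prove that the solution is global. Its derivatives, including the normal ones, are bounded uniformly in time and in $\nu$. As $\nu\to0$, the velocity and the deformation gradient converge uniformly up to the wall and uniformly for $0\le t<\infty$. The case $\nu=0$ gives global existence for incompressible elastodynamics with a clamped boundary.

## 1. Introduction

Let $d\in\{2,3\}$ and $\Omega=\{x=(x',y)\in\mathbb R^d:y>0\}$. We study
$$
\begin{gathered}
u_t+u\cdot\nabla u+\nabla\pi=\nu\Delta u+\operatorname{div}(\mathsf F\mathsf F^T)+f,\qquad \mathsf F_t+u\cdot\nabla \mathsf F=\nabla u\,\mathsf F,\\
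\operatorname{div}u=0,\qquad u|_{y=0}=0.
\end{gathered}\tag{1.1}
$$
Here $\mathsf F$ is the gradient of a volume-preserving deformation $x\mapsto x+\xi(t,x)$ that fixes the wall. Put $G=\nabla\xi$, let $A$ be the adjugate of $I+G$, and set
$$H_\nu(\xi)=\xi_{tt}-\Delta\xi-\nu\operatorname{div}(AA^T\nabla\xi_t),$$
acting componentwise. In material coordinates (1.1) becomes
$$(I+G)^T\big(H_\nu(\xi)-f\big)+\nabla\pi=0,\qquad \det(I+G)=1,\qquad \xi|_{y=0}=0.\tag{1.2}$$
The force $f$, which may be zero, is prescribed in material coordinates. We write $\partial=(\partial_t,\nabla)$ and $U=\partial\xi$. Thus $U$ is $(u,\mathsf F-I)$ along particle paths.

### Previous results

**No-slip wall, vanishing viscosity.** Wang and Xie [WX] discovered that elasticity prevents strong boundary layers. They proved the inviscid limit for the compressible version of (1.1) in the half-plane. Gu, Wang and Xie [GWX] treated the half-space. Both results hold on a short time interval. For degenerate $\mathsf F$, where boundary layers return, see [LWXZ].

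**No-slip wall, fixed viscosity.** Lin and Zhang [LZ] constructed small global solutions for fixed $\nu>0$, by an argument that relies on dissipation. For $\nu=0$, Hrusa and Renardy [HR] proved local existence.

**No boundary.** Small global solutions for $\nu=0$ are due to Ebin [E] and Sideris–Thomases [ST] in $\mathbb R^3$, and to Lei [L] and X. Wang [W] in $\mathbb R^2$. Global bounds uniform in $\nu$ are due to Kessenich [K] in $\mathbb R^3$ and to Cai, Lei, Lin and Masmoudi [CLLM] in $\mathbb R^2$. These results require spatially localized data. Zhang and Zhou [ZZ] treated $\nu=0$ in critical Besov spaces.

Global limits with a boundary are also known for other models under slip conditions, with part of the viscosity kept fixed; see [GPWY].

The natural question is whether elasticity suppresses the no-slip boundary layer for all time. One must ask this for the incompressible system, because compressible pressure waves are genuinely nonlinear and are expected to form shocks (cf. [J]). To my knowledge, even global existence for the limit system with a clamped wall was open. We answer the question affirmatively near equilibrium.

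### The result

Fix an integer $n\ge8$. The data $\mathcal I$ consist of $f$, the initial values $\xi_j=\partial_t^j\xi(0)$ for $j\le n+1$, and $\pi_j=\partial_t^j\pi(0)$ for $j\le n-1$. Their size is
$$\|\mathcal I\|=\sum_{|\alpha|\le n}\|\partial^\alpha f\|_{L^1(\mathbb R_+;L^2(\Omega))}+\sum_j\|\xi_j\|_{H^{n+2}(\Omega)}+\sum_j\|\nabla\pi_j\|_{H^n(\Omega)}.$$
We call $\mathcal I$ *$\nu$-compatible* if every $\xi_j$ vanishes on the wall and, at $t=0$, the first equation of (1.2) holds with $n-1$ time derivatives and the second with $n+1$. These are the usual necessary conditions for smoothness. Under them, $\xi_0,\xi_1,f$ determine the other $\xi_j$ and the $\nabla\pi_j$.

A *solution* is required to satisfy $\partial^\alpha U\in L^\infty_{\rm loc}([0,\infty);L^2(\Omega))$ for $|\alpha|\le4$, with $x+\xi(t,x)$ a diffeomorphism of $\Omega$.

**Theorem.** *There are $\delta_0,C>0$, depending only on $d$ and $n$, such that the following holds for $\delta\le\delta_0$.*

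**(i)** *Let $\nu\in[0,1]$ and let $\mathcal I^\nu$ be $\nu$-compatible with $\|\mathcal I^\nu\|\le\delta$. Then (1.2) has a unique global solution, and*
$$\sup_{t\ge0}\sum_{|\alpha|\le n-3}\|\partial^\alpha U^\nu(t)\|_{L^2(\Omega)}\le C\delta.$$

**(ii)** *For such data $\mathcal I^\nu,\mathcal I^0$ and all $t\ge0$,*
$$\|U^\nu(t)-U^0(t)\|_{L^\infty(\Omega)}\le C\delta\nu(1+t)+C\|\mathcal I^\nu-\mathcal I^0\|.$$

**(iii)** *We have $\|U^0(t)\|_{L^\infty}\to0$ as $t\to\infty$. If $\mathcal I^\nu\to\mathcal I^0$, then*
$$\lim_{\nu\to0}\ \sup_{t\ge0}\|U^\nu(t)-U^0(t)\|_{L^\infty(\Omega)}=0,$$
*and the same holds for $(u^\nu,\mathsf F^\nu)$ in Eulerian coordinates.*

**(iv)** *Suppose also that $\big((t\partial_t+x\cdot\nabla)f,\ x\cdot\nabla\xi_j,\ x\cdot\nabla\pi_j\big)$, formed from $\mathcal I^0$, has finite size $\delta^*$. Then $\|U^0(t)\|_{L^\infty}\le C(\delta+\delta^*)t^{-1/4}$, and*
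$$\sup_{t\ge0}\|U^\nu(t)-U^0(t)\|_{L^\infty(\Omega)}\le C(\delta+\delta^*)\nu^{1/5}+C\|\mathcal I^\nu-\mathcal I^0\|.$$

A fluid started from rest by any small force vanishing near $t=0$ is compatible for every $\nu$, with $\mathcal I^\nu=\mathcal I^0$. The proof also shows that every inviscid solution in (i) is a uniform limit of viscous no-slip solutions with the same force. The number of derivatives has not been optimized.

### Method

In the whole space, (1.2) has a wave-map structure [ZZ]. It can therefore be treated by the solution of the division problem of Tataru [T] and Candy–Herr [CH]. The wall causes two new difficulties. It creates a pressure that is linear in the solution, and waves grazing the wall have no $L^2$ trace on it.

We use a space built from $p$-variation with $p<2$, together with a viscosity-dependent Fourier restriction norm. The main new step is to solve the linear no-slip problem in this space without loss, uniformly in $\nu$ (Section 4). Ukai's transformation [U] removes the pressure. Reflection at the wall is then controlled by Young's integration inequality, which applies because $p<2$. The nonlinear estimates can be proved in the whole space and restricted.

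## 2. Function spaces

In Sections 2–4, functions are defined on $\mathbb R^{1+d}$ and $0<\nu\le1$. **Implicit constants never depend on $\nu$.**

The variable dual to $z=(t,x)$ is $\Xi=(\tau,\zeta)$, where $\zeta=(k,\eta)$ is dual to $(x',y)$. We write $\Gamma=\{y=0\}$. An unmarked norm $\|\cdot\|$ of a function is its $L^2$ norm in all its variables. Let $u_\lambda=P_\lambda u$, $\lambda\in2^{\mathbb Z}$, be a smooth *space-time* Littlewood–Paley decomposition. A function has *frequency $\lambda$* if its spectrum lies in $|\Xi|\sim\lambda$. A multiplier is *spatial* if its symbol depends only on $\zeta$.

Put
$$L=\partial_t^2-\Delta-\nu\Delta\partial_t,\qquad L_\pm=\partial_t\mp i|\nabla|,$$
$$\gamma=\gamma_\lambda=\min(\nu\lambda^2,\lambda),\qquad \mathfrak m(\Xi)=\big||\tau|-|\zeta|\big|+\gamma_{|\Xi|}.$$
The function $\mathfrak m$ is uniformly Lipschitz. The symbol of $L$ is $\ell=(1+i\nu\tau)|\zeta|^2-\tau^2$. Considering $|\tau|\sim|\zeta|$ and its complement separately gives
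$$|\ell|\sim|\Xi|\mathfrak m+\nu|\tau||\zeta|^2,\qquad\text{and}\qquad |\ell|\sim|\Xi|\mathfrak m\ \text{ if }\nu|\tau|\lesssim1.\tag{2.1}$$

Fix the dual exponents $p=15/8$ and $q=15/7$. For $g:\mathbb R\to L^2_x$, the $r$-variation is
$$|g|_r=\sup_{t_0<t_1<\cdots}\Big(\sum_j\|g(t_{j+1})-g(t_j)\|^r\Big)^{1/r}.$$
The $\pm$ *profile* of $u$ is $e^{\mp it|\nabla|}u$. A *step wave* is a finite sum $\phi=\sum_j1_{I_j}(t)e^{\pm it|\nabla|}\phi_j$, with one sign and disjoint intervals. We put $[\phi]_r=(\sum_j\|\phi_j\|^r)^{1/r}$. The space $U^2_\pm$ consists of $\ell^1$ sums of step waves with $[\phi]_2\le1$.

Let $\Pi_m$, $m\in2^{\mathbb Z}$, project onto $m\le\mathfrak m<2m$. Define
$$\|u\|_{X^b}=\sum_m m^b\|\Pi_mu\|,\qquad \|u\|_{V_\pm}=|e^{\mp it|\nabla|}u|_p+\gamma_\lambda^{1/2}\|u\|,$$
$$\|F\|_{Y_\pm}=\Big|\int_0^te^{\mp it'|\nabla|}F(t')\,dt'\Big|_p=\sup_{[\phi]_q\le1}|\langle F,\phi\rangle|.$$
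The last supremum is over $\pm$ step waves with bounded intervals. For functions of frequency $\lambda$, set
$$\|u\|_{S_\lambda}=\inf\Big(\|u^0\|_{X^{1/2}}+\sum_\pm\|u^\pm\|_{V_\pm}\Big),\qquad \|F\|_{N_\lambda}=\inf\Big(\|F^0\|_{X^{-1/2}}+\sum_\pm\|F^\pm\|_{Y_\pm}\Big).$$
The infima are over decompositions $u=u^0+u^++u^-$ and $F=F^0+F^++F^-$ in $L^2$, with $\pm\tau\ge0$ on the spectrum of $F^\pm$.

Finally, $E_m^\pm$ has symbol $\varphi((\tau\mp|\zeta|)/m)$, where $\varphi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$.

**Lemma 1.** *Let $u,F$ have frequency $\lambda$.*

(a) *Bounded spatial multipliers and convolutions with $L^1$ kernels are bounded in all these norms. In particular $\|\partial u\|_{S_\lambda}\sim\lambda\|u\|_{S_\lambda}$.*

(b) *$E_m^\pm$ is bounded on $V_\pm$ and $Y_\pm$, and for $r=p,2$,*
$$m^{1/r}\|(1-E_m^\pm)u\|_{L^r_tL^2_x}\lesssim\|u\|_{V_\pm},\qquad \|E_m^\pm F\|\lesssim m^{1/2}\|F\|_{Y_\pm}.$$

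(c) *We have $m^{1/2}\|\Pi_mu\|\lesssim\|u\|_{S_\lambda}$ and*
$$\gamma^{1/2}\|u\|\lesssim\|u\|_{S_\lambda}\lesssim\lambda^{1/2}\|u\|,\qquad \lambda^{-1/2}\|F\|\lesssim\|F\|_{N_\lambda}\lesssim\gamma^{-1/2}\|F\|.$$

(d) *Up to a constant factor in the infima, all pieces may be taken of frequency $\lambda$, and the $\pm$ pieces may be taken with spectrum in the cone $\big|\tau\mp|\zeta|\big|\le|\zeta|/10$.*

(e) *We can write $u=\tilde u^++\tilde u^-$, with pieces of frequency $\lambda$ and $\|\tilde u^\pm\|_{U^2_\pm}+\lambda^{-1/2}\|L_\pm\tilde u^\pm\|\lesssim\|u\|_{S_\lambda}$. Consequently*
$$\|u\|_{L^\infty_tL^2_x}+\lambda^{\frac14-\frac d2}\|u\|_{L^4_tL^\infty_x}+\lambda^{-1}\|\partial_yu\|_{L^2(\Gamma)}\lesssim\|u\|_{S_\lambda}.\tag{2.2}$$

*Proof.* (a) The norms are translation invariant, and spatial multipliers commute with the wave groups.

(b) The operator $E_m^\pm$ mollifies the profile in time at scale $1/m$. Use $\|g(\cdot+h)-g\|_{L^r_tL^2_x}\le|h|^{1/r}|g|_p$ for $r\ge p$. For $F$, apply this to the primitive of the profile, noting that the derivative of the mollifier has mean zero.

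(c) This follows from (b) and $\gamma\lesssim\mathfrak m\lesssim\lambda$.

(d) Apply smooth cutoffs. By (b), the discarded parts can be put into $X^{1/2}$ and $X^{-1/2}$.

(e) We use two standard embeddings ([KT], [HHK], [CH]). A continuous profile that vanishes at $-\infty$ has $U^2$ norm $\lesssim|g|_p$, since $p<2$. A profile with time frequencies $O(m)$ has $U^2$ norm $\lesssim m^{1/2}\|g\|$. Apply the second to $\Pi_mu^0$, split according to the sign of $\tau$. The bound on $L_\pm u^\pm$ follows from (b), since $\|L_\pm u^\pm\|_{Y_\pm}\le\|u^\pm\|_{V_\pm}$; for $u^0$ it is immediate.

The bounds in (2.2) now reduce to free waves. The first two are the energy and Strichartz estimates [KeT]. The third follows from Plancherel and the substitution $\eta\mapsto|\zeta|$, whose Jacobian is $|\eta|/|\zeta|$. ∎

Fix an integer $s\ge2$ and let $\omega(\lambda)=\lambda^{1/2}+\lambda^s$. Then
$$\lambda^{d/2}+\lambda^{(d+1)/2}\lesssim\omega(\lambda),\qquad \sum_{\kappa\lesssim\lambda}\omega(\kappa)\lesssim\omega(\lambda).\tag{2.3}$$
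Define
$$\|u\|_S=\sum_\lambda\omega(\lambda)\|u_\lambda\|_{S_\lambda},\qquad \|F\|_N=\sum_\lambda\omega(\lambda)\|F_\lambda\|_{N_\lambda},$$
$$\|K\|_D=\sum_\lambda\omega(\lambda)\big(\nu^{1/2}\|K_\lambda\|+\nu\lambda^{-1/2}\|\nabla K_\lambda\|\big),\qquad \|\xi\|_Z=\|\partial\xi\|_S+\|\nabla\xi_t\|_D.$$

By Lemma 1(c), these are Banach spaces, $N\subset H^1(\mathbb R^{1+d})$, and elements of $S$ have integrable Fourier transforms. We identify $\xi\in Z$ with a function $\hat\xi$ such that $|\Xi|\hat\xi\in L^1$, and fix the additive constant by $\xi(0)=0$. Multipliers act on $\hat\xi$. The condition $\xi|_\Gamma=0$ is equivalent to $\int\hat\xi\,d\eta=0$ almost everywhere. It defines a closed subspace $Z_0$.

By (2.2) and Bernstein's inequality,
$$\|u\|_{L^\infty}+\|u\|_{L^4_tL^\infty_x}+\sum_{1\le|\alpha|\le s}\|\partial^\alpha u\|_{L^\infty_tL^2_x}\lesssim\|u\|_S.\tag{2.4}$$
Moreover $\|u(t)\|_{L^\infty}+\|\partial u(t)\|_{L^2}\to0$ as $t\to-\infty$, because this holds for each $u_\lambda\in L^2$.

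Let $\|F\|_{W^j}=\sum_{|\alpha|\le j}\|\partial^\alpha F\|_{L^1_tL^2_x}$. Using $\|F\|_{Y_\pm}\le\|F\|_{L^1_tL^2_x}$ near the cones, and Bernstein's inequality for the other terms, we obtain
$$\|F\|_N\lesssim\|F\|_{W^{s+1}},\qquad \|h\|_S+\|h_t\|_D\lesssim\|h\|_{W^{s+3}}.\tag{2.5}$$

**Lemma 2.** *$L:Z\to N$ is an isomorphism, uniformly in $\nu$. Also*
$$\|\nu\nabla K\|_N\lesssim\|K\|_D,\qquad \|u\|_Z\lesssim\sum_\lambda\omega(\lambda)\lambda^{-1/2}\big\|(\lambda^2+\nu|\tau||\zeta|^2)\hat u_\lambda\big\|.\tag{2.6}$$

*Proof.* The inequalities (2.6) follow from Lemma 1(c), from $\gamma^{-1/2}\le\nu^{-1/2}\lambda^{-1}+\lambda^{-1/2}$, and from $\nu^{1/2}|\tau||\zeta|\lesssim\lambda^{-1/2}(\lambda^2+\nu|\tau||\zeta|^2)$.

If $\nu\lambda\ge1$, then $\gamma=\lambda$. The $\lambda$-terms of $\|u\|_Z$ and $\|Lu\|_N$ are both comparable to $\omega(\lambda)\lambda^{-1/2}\|\ell\hat u_\lambda\|$.

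Let $\nu\lambda<1$. The $D$ term is then dominated by the $S$ term, and (2.1) matches the $X$ pieces. For $u^+$ localized as in Lemma 1(d),
$$\|L_-L_+u^+\|_{Y_+}+\gamma^{-1/2}\|\nu\Delta u^+_t\|\lesssim\lambda\|u^+\|_{V_+}.$$
This bounds $L$.

Conversely, given a localized $F^+$, put $u=L_-^{-1}(L_++\gamma)^{-1}F^+$. If $\Psi$ is a primitive of the profile of $F^+$, the profile of $L_-u$ is
$$\int_0^\infty\gamma e^{-\gamma h}\big(\Psi(t)-\Psi(t-h)\big)\,dh.$$
Hence $\lambda\|u\|_{V_+}\lesssim\|F^+\|_{Y_+}$. The error $Lu-F^+=-\gamma L_-u-\nu\Delta u_t$ has $L^2$ norm $\lesssim\gamma^{1/2}\|F^+\|_{Y_+}$, so it is an $X^{-1/2}$ piece. The other sign is identical. ∎

## 3. Product estimates

We use the following theorem of Candy [C, Theorem 1.7], with both Lebesgue exponents equal to $2$. Its specialization to the cone, by angular rescaling, is in [CH, Section 3].

**Bilinear restriction theorem.** *Let $2\le a\le b<3$, $\mu\le\lambda$ and $0<\theta\lesssim1$. Let $u,v$ be step waves with signs $\epsilon_1,\epsilon_2$ and spatial spectra in $|\zeta|\sim\mu$ and $|\zeta|\sim\lambda$. Suppose that the directions $\epsilon_j\zeta/|\zeta|$ lie in two caps of radius $\ll\theta$ at distance $\sim\theta$. Then*
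$$\|uv\|\lesssim\theta^{\frac{d-3}2}\mu^{\frac{d-1}2}(\lambda/\mu)^{(d+1)(\frac12-\frac1a)}[u]_a[v]_b.\tag{3.1}$$

Let $Q$ denote any null form $Q_{ij}(u,v)=\partial_iu\,\partial_jv-\partial_ju\,\partial_iv$ with $0\le i,j\le d$. We call it *spatial* if $i,j\ge1$. On step waves, $\partial_0$ means $\pm i|\nabla|$.

**Lemma 3.** *Let $u,\phi$ be step waves, and let $u$ have spatial spectrum in $|\zeta|\lesssim\mu$. Then*
$$\|Q(u,\phi)\|\lesssim\mu^{\frac{d-1}2}[\nabla u]_2[\nabla\phi]_2.\tag{3.2}$$
*If $Q$ is spatial and $\phi$ has spatial spectrum in $|\zeta|\sim\lambda$, for any $\lambda$, then*
$$\|Q(u,\phi)\|\lesssim\mu^{\frac{d-1}2}[\nabla u]_2[\nabla\phi]_q,\tag{3.3}$$
$$\|1_{|\nabla|\le\kappa}Q(u,\phi)\|\lesssim\kappa^{\frac{d-1}2}[\nabla u]_2[\nabla\phi]_q\qquad(\kappa\ll\lambda).\tag{3.4}$$

*Proof.* For (3.2) it suffices to treat free waves, and we follow Klainerman–Machedon [KM]. For input frequencies $\zeta_1,\zeta_2$, put
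$$\theta=\big|\epsilon_1\zeta_1/|\zeta_1|-\epsilon_2\zeta_2/|\zeta_2|\big|.$$
The symbol of $Q$ is $\sigma|\zeta_1||\zeta_2|$ with $|\sigma|\lesssim\theta$. The function $\zeta_1\mapsto\epsilon_1|\zeta_1|+\epsilon_2|\zeta-\zeta_1|$ has gradient of length $\theta$. By Plancherel, Cauchy–Schwarz and the coarea formula, the squared constant in (3.2) is at most
$$C\sup_\Sigma\int_\Sigma|\sigma|^2\theta^{-1}\,dS.$$
Here $\Sigma$ runs over the nondegenerate level sets, intersected with the spectrum of $u$. These level sets are ellipsoids or sheets of hyperboloids, so they bound convex sets. Their area in a ball of radius $\mu$ is $O(\mu^{d-1})$, which proves (3.2).

In the setting of (3.4) we also have $|\sigma|\lesssim\kappa/\lambda$. Split both spectra into cubes of side $\kappa$. Each cube interacts with $O(1)$ others, so the same argument gives
$$\|1_{|\nabla|\le\kappa}Q(u,\phi)\|\lesssim(\kappa/\lambda)^{1/2}\kappa^{\frac{d-1}2}[\nabla u]_2[\nabla\phi]_2.\tag{3.5}$$

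Next we prove (3.3) with any $r\in[2,3)$ in place of $q$. By dyadic summation we may assume that $u$ has spectrum in $|\zeta|\sim\mu$. Make a Whitney decomposition of the pairs of directions. At scale $\theta$ there are $O(\theta^{1-d})$ caps, each with $O(1)$ partners. In coordinates adapted to a pair of caps, each term of $Q$ contains a transverse derivative, which gains $\theta$.

Apply (3.1) with $(a,b)=(2,r)$ if $\mu\le\lambda$. If $\mu>\lambda$, exchange the two factors and take $a=b=r$. In both cases the frequency factor is at most $\mu^{(d-1)/2}$. The cap pieces satisfy $\sum_c[\nabla u_c]_2^2\lesssim[\nabla u]_2^2$ and $\sum_c[\nabla\phi_c]_r^r\lesssim[\nabla\phi]_r^r$. By Hölder's inequality, summing over caps costs $\theta^{-(d-1)(1/2-1/r)}$. The total power of $\theta$ is $(d-1)/r>0$, so the scales can be summed.

In (3.4), only the part of $u$ with $|\zeta|\lesssim\lambda$ matters. The case $r=5/2$ therefore bounds its left side by $C(\lambda/\kappa)\kappa^{(d-1)/2}[\nabla u]_2[\nabla\phi]_{5/2}$. Fix $u$ and the intervals of $\phi$, and interpolate this bound with (3.5) in the sequence $(\phi_j)$. Since $\frac1q=\frac23\cdot\frac12+\frac13\cdot\frac25$, we obtain (3.4). ∎

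If $u,v$ have frequencies $\mu\lesssim\lambda$, then (3.2) and Lemma 1(e) give
$$\|Q(u,v)\|\lesssim\mu^{\frac{d-1}2}\|\partial u\|_{S_\mu}\|\partial v\|_{S_\lambda}.\tag{3.6}$$
Indeed, replacing $\partial_t$ by $\pm i|\nabla|$ produces two kinds of error. Those containing $L_\pm\tilde u^\pm$ are bounded in $L^2_tL^\infty_x\times L^\infty_tL^2_x$. Those containing $L_\pm\tilde v^\pm$ are bounded in $L^\infty\times L^2$.

The next lemma adapts the high-modulation argument of [CH].

**Lemma 4.** *Let $\mu\ll\lambda$, and let $m\sim C_0(\mu+\gamma_\lambda)$ be dyadic, with $C_0$ large. Functions $v,F$ of frequency $\lambda$ split into parts $v^{\rm lo}+v^{\rm hi}$ and $F^{\rm lo}+F^{\rm hi}$ of frequency $\lambda$, with the following properties. We have $\mathfrak m\lesssim m$ on the spectrum of $v^{\rm lo}$, and*
$$\|v^{\rm lo}\|_{S_\lambda}\lesssim\|v\|_{S_\lambda},\qquad \|F^{\rm lo}\|\lesssim m^{1/2}\|F\|_{N_\lambda}.$$
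*For every $b$ of frequency $\mu$ with $\mu^{d/2}\|b\|_{S_\mu}\le1$,*
$$\|b\,\partial v^{\rm hi}\|_{S_\lambda}\lesssim\|\partial v\|_{S_\lambda},\qquad \|bF^{\rm hi}\|_{N_\lambda}\lesssim\|F\|_{N_\lambda}.$$

*Proof.* Take decompositions as in Lemma 1(d). Put
$$v^{\rm hi}=\sum_{m'\ge m}\Pi_{m'}v^0+\sum_\pm(1-E^\pm_m)v^\pm,$$
and define $F^{\rm hi}$ in the same way. The claims about the low parts follow from Lemma 1(b).

We have $\|b\|_{L^\infty}\lesssim1$, and multiplication by $b$ changes $\mathfrak m$ by $O(\mu)$. This handles the $X$ pieces.

Since $\sup_t\int|\zeta||\hat b(t,\zeta)|\,d\zeta+\|b_t\|_{L^\infty}\lesssim\mu$, the commutator $[L_+,b]$ has norm $O(\mu)$ on $L^2_x$. Thus $M(t)=e^{-it|\nabla|}b(t)e^{it|\nabla|}$ satisfies $\|M\|\lesssim1$ and $\|M'\|\lesssim m$ in operator norm. For any partition, the increments of $Mg$ are bounded by a constant times
$$\|g(t_{j+1})-g(t_j)\|+\min\big(1,m(t_{j+1}-t_j)\big)\|g(t_j)\|.$$
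Tile $\mathbb R$ by intervals $J$ of length $1/m$. The minima with $t_j\in J$ add up to at most $2$. Therefore
$$|Mg|_p^p\lesssim|g|_p^p+\sum_J\sup_J\|g\|^p\lesssim|g|_p^p+m\|g\|^p_{L^p_tL^2_x}.\tag{3.7}$$
With Lemma 1(b), this handles the $V$ pieces.

For a piece with $\|F^+\|_{Y_+}=1$, put $w=L_+^{-1}(1-E_m^+)F^+$. Its profile is $\Psi$ minus its mollification, with $\Psi$ as in Lemma 2. Hence the right side of (3.7) is $O(1)$ for this profile, and $\|w\|\lesssim m^{-1/2}$. Write
$$bL_+w=L_+(bw)-[L_+,b]w.$$
The first term is $O(1)$ in $Y_+$ by (3.7). The second has $L^2$ norm $O(\mu m^{-1/2})$ and spectrum in $\mathfrak m\gtrsim m$, so it is $O(1)$ in $X^{-1/2}$. The other sign is identical. ∎

Let $\mathbb P$ be the Leray projection on $\mathbb R^d$.

**Proposition 5.** *We have*
$$\|Q(u,v)\|_S\lesssim\|\partial u\|_S\|\partial v\|_S,\tag{A}$$
$$\|\mathbb P(F\nabla u)\|_N\lesssim\|\partial u\|_S\|F\|_N,\tag{B}$$
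$$\|bK\|_D\lesssim\|b\|_S\|K\|_D.\tag{C}$$

*Proof.* Take $u,b$ of frequency $\mu$ and $v,F,K$ of frequency $\lambda$. Let $\kappa$ be the output frequency. All the dyadic bounds below can be summed by (2.3).

(A) Normalize $\|\partial u\|_{S_\mu}=\|\partial v\|_{S_\lambda}=1$. If $\mu\sim\lambda$, then Lemma 1(c) and (3.6) give $\|P_\kappa Q\|_{S_\kappa}\lesssim\kappa^{1/2}\mu^{(d-1)/2}\lesssim\mu^{d/2}$.

By symmetry, the remaining case is $\mu\ll\lambda$. Lemma 4 bounds the contribution of $v^{\rm hi}$ by $C\mu^{d/2}$. By (3.6), and alternatively by Hölder's inequality,
$$\|Q(u,v^{\rm lo})\|\lesssim\mu^{d/2}\min(\mu^{-1/2},\gamma_\lambda^{-1/2})\sim\mu^{d/2}m^{-1/2}.$$
This function has spectrum in $\mathfrak m\lesssim m$, so its $X^{1/2}$ norm is $O(\mu^{d/2})$.

(B) Normalize $\|\partial u\|_{S_\mu}=1$. We first show that
$$\|P_\kappa\mathbb P(F\nabla u)\|_{N_\kappa}\lesssim\min(\lambda,\mu)^{\frac{d-1}2}\|F\|.\tag{3.8}$$
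Split the output by smooth conic cutoffs. Away from the cones, Bernstein's inequality bounds the $X^{-1/2}$ norm by $C\kappa^{-1/2}\min(\kappa,\lambda,\mu)^{d/2}\|F\|$, which suffices.

Near the cones we use the $Y_\pm$ norms. By Lemma 1(a), it suffices to test $\mathbb P(F\nabla u)$ against vector step waves $\phi$ with spatial spectrum in $|\zeta|\sim\kappa$. Now
$$\nabla u\cdot\mathbb P\phi=\sum_{1\le i<j\le d}Q_{ij}\big(u,\Delta^{-1}(\partial_j\phi_i-\partial_i\phi_j)\big).$$
Thus (3.8) follows from Lemma 1(e), together with (3.3) if $\lambda\gtrsim\mu$ and (3.4) if $\lambda\ll\mu$.

If $\lambda\lesssim\mu$, the right side of (3.8) is $\lesssim\lambda^{d/2}\|F\|_{N_\lambda}$. If $\mu\ll\lambda$, the required bound is $C\mu^{d/2}\|F\|_{N_\lambda}$. Lemma 4 gives it for $F^{\rm hi}$. For $F^{\rm lo}$, use (3.8) when $\mu\ge\gamma_\lambda$, and use Hölder's inequality with Lemma 1(c) when $\mu<\gamma_\lambda$.

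(C) Normalize $\|b\|_{S_\mu}=1$. If $\mu\ll\lambda$, use $\|b\|_{L^\infty}\lesssim\mu^{d/2}$, $\lambda^{-1/2}\|\nabla b\|_{L^\infty}\lesssim\mu^{(d+1)/2}$ and $\nu\le\nu^{1/2}$.

If $\lambda\lesssim\mu$, we must bound $(\nu^{1/2}+\nu\mu^{1/2})\|bK\|$. The estimate $\|bK\|\lesssim\lambda^{d/2}\|K\|$ handles the first term, and also the second when $\mu\le1$. For $\mu>1$ we have $\nu\mu\le\gamma_\mu$, so
$$\nu\mu^{1/2}\|b\|\,\|K\|_{L^\infty}\lesssim\nu^{1/2}\lambda^{(d+1)/2}\|K\|.\qquad∎$$

## 4. The linear problem with a wall

**Proposition 6.** *For every $F\in N$ there is $w\in Z_0$ with $Lw=F$ in $y>0$ and $\|w\|_Z\lesssim\|F\|_N$.*

*Proof.* For $\tau\ne0$, write
$$\ell=(1+i\nu\tau)(\eta^2+\rho^2),\qquad \rho^2=|k|^2-\frac{\tau^2}{1+i\nu\tau},\qquad \rho=\rho_1+i\rho_2,\quad\rho_1>0.$$
Note that $|\rho|\le|(\tau,k)|$. It suffices to treat the $Y$ and $X$ pieces at a single frequency $\lambda$.

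**Step 1: $Y$ pieces.** We may assume $\nu\lambda<1$, since otherwise the $N_\lambda$ and $X^{-1/2}$ norms are equivalent. Let $F=F^+$ be localized as in Lemma 1(d), with $\|F\|_{Y_+}=1$.

Let $F^o$ be the odd extension of $F|_{y>0}$. Its spectrum has $\tau\sim\lambda$ and $|k|\lesssim\lambda$, and $\|F^o\|\lesssim\lambda^{1/2}$. Let $\psi$ be a smooth real radial spatial cutoff to $|\zeta|\sim\lambda$. Choose it equal to $1$ for $\tau/2\le|\zeta|\le2\tau$, for all these $\tau$. We claim that
$$\|\psi F^o\|_{Y_+}\lesssim1.\tag{4.1}$$

Let $\phi_0$ be odd in $y$ with $\|\phi_0\|=1$. Put $\phi=e^{it|\nabla|}\psi\phi_0$ and $\Phi=\psi(1_{y>0}\phi)$. We first show that the profile of $\Phi$ has $2$-variation $O(1)$. Since $\phi|_\Gamma=0$,
$$L_+L_-\Phi=-\psi\big(\delta_{y=0}\,\partial_y\phi\big).$$
By duality, the $2$-variation of the profile of $L_-\Phi$ is
$$\sup\Big|\int_\Gamma\partial_y\phi\ \overline{\psi v}\Big|,\tag{4.2}$$
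the supremum being over step waves $v=\sum_j1_{I_j}e^{it|\nabla|}v_j$ with $[v]_2\le1$.

Fix $k$. Let $a(t)$ and $g_j(t)$ be the $x'$-Fourier transforms of $\partial_y\phi|_\Gamma$ and $(\psi e^{it|\nabla|}v_j)|_\Gamma$, multiplied by $e^{-it|k|}$. Their time frequency is $\sigma=|\zeta|-|k|\sim\eta^2/\lambda$, and $|d\sigma/d\eta|\sim|\eta|/\lambda$. Plancherel gives
$$\|a\|_{\dot H^{-1/4}}\lesssim\lambda^{3/4}\|\hat\phi_0(k,\cdot)\|,\qquad \|g_j\|_{\dot H^{1/4}}\lesssim\lambda^{1/4}\|\hat v_j(k,\cdot)\|.$$
Furthermore,
$$\Big\|\sum_j1_{I_j}g_j\Big\|^2_{\dot H^{1/4}}\le2\sum_j\|1_{I_j}g_j\|^2_{\dot H^{1/4}}\lesssim\sum_j\|g_j\|^2_{\dot H^{1/4}}.$$
The first inequality holds because at most two summands contribute at each point of the Gagliardo double integral. The second holds because characteristic functions of intervals are uniformly bounded multipliers on $\dot H^{1/4}(\mathbb R)$ [S].

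Integrating in $k$ shows that (4.2) is $O(\lambda)$. On the spectrum of $\Phi$ we have $\tau\sim|\zeta|\sim\lambda$, so $L_-^{-1}$ acts there by a kernel of $L^1$ norm $O(1/\lambda)$. Hence $g=e^{-it|\nabla|}\Phi$ satisfies $\sup_t\|g(t)\|+|g|_2\lesssim1$.

Let $\Psi$ be a primitive of the profile of $F$. Since $\frac1p+\frac12>1$, Young's inequality [Y] gives, for every bounded interval $I$,
$$\Big|\int_I\langle\psi F^o,e^{it|\nabla|}\phi_0\rangle\,dt\Big|=2\Big|\int_I\langle d\Psi,g\rangle\Big|\lesssim|\Psi|_{p;I},$$
where $|\Psi|_{p;I}$ is the $p$-variation on $I$. Take the supremum over odd $\phi_0$, and sum $p$-th powers over disjoint intervals. This proves (4.1).

By Lemma 2, the odd function $w_1=L^{-1}\psi F^o$ satisfies $\|w_1\|_Z\lesssim\omega(\lambda)$.

The remainder $r=L^{-1}(1-\psi)F^o$ is also odd, and $|\ell|\gtrsim\lambda^2+|\zeta|^2$ on its spectrum. Thus
$$\|\partial_y^jr\|_{L^2(y>0)}\lesssim\lambda^{j-3/2}$$
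for $j\le2$. In $y>0$ we have $(\rho^2-\partial_y^2)r=(1+i\nu\tau)^{-1}(F-\psi F^o)$, and the right side has frequency $\lambda$. By induction the bound holds for every $j$. Extend $r|_{y>0}$ by a reflection of high order in $y$, obtaining $w_2$. By (2.6), $\|w_2\|_Z\lesssim\omega(\lambda)$. Take $w=w_1+w_2$.

**Step 2: $X$ pieces.** Let $F=\Pi_mF$ have frequency $\lambda$. Fix a Schwartz function $\vartheta$ with $\vartheta(y)=e^{-y}$ for $y\ge0$. Define
$$c(\tau,k)=\frac1{2\pi}\int\frac{\hat F\,d\eta}{\eta^2+\rho^2},\qquad \hat F_*=-c\,(\eta^2+\rho^2)\rho_1^{-1}\hat\vartheta(r),\qquad r=\frac{\eta+\rho_2}{\rho_1}.$$
The function $\rho_1^{-1}\hat\vartheta(r)$ is the Fourier transform of $e^{-i\rho_2y}\vartheta(\rho_1y)$, which equals $e^{-\rho y}$ for $y\ge0$. Hence $F_*$ vanishes for $y>0$, and $w=L^{-1}(F+F_*)$ has zero trace. It remains to prove
$$\|F_*\|_N\lesssim\omega(\lambda)m^{-1/2}\|F\|.\tag{4.3}$$

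Restrict to $|(\tau,k)|\sim\Lambda$, with $\Lambda\lesssim\lambda$ dyadic. Let $a(\tau,k)=\|\hat F(\tau,k,\cdot)\|_{L^2_\eta}$. The factorization $\eta^2+\rho^2=(\rho+i\eta)(\rho-i\eta)$ gives
$$\rho_1|\rho|\le|\eta^2+\rho^2|\lesssim\rho_1|\rho|\langle r\rangle^2.\tag{4.4}$$
On the shell $\langle r\rangle\sim2^j$ we have $\Lambda\lesssim|\Xi|\lesssim2^j\Lambda$. The $L^2_\eta$ norm of $\hat F_*$ there is $O_M(2^{-Mj}\rho_1^{1/2}|\rho||c|)$ for every $M$. This decay absorbs all powers of $2^j$ below.

*The region $\nu|\tau|>1$.* Here $\mathfrak m\sim|\Xi|$, so $m\sim\lambda$. Also $|\arg\rho^2|\le3\pi/4$, so $|\eta^2+\rho^2|\sim\eta^2+|\rho|^2$. If $\Lambda\ll\lambda$, then $|\eta|\sim\lambda$ on the spectrum of $F$. In all cases Cauchy–Schwarz gives $|\rho|^{3/2}|c|\lesssim(\Lambda/\lambda)^{3/2}a$. The contribution to $\|F_*\|_N$ is therefore
$$\lesssim\omega(\Lambda)\Lambda^{-1/2}\big\||\rho|^{3/2}c\big\|\lesssim\omega(\Lambda)\lambda^{-1/2}\|F\|.$$

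*The region $\nu|\tau|\le1$.* Subdivide according to the dyadic size $B$ of $\rho_1|\rho|$. By (2.1) and (4.4), $\mathfrak m\gtrsim B/(2^j\Lambda)$ on the $j$-th shell. Each subregion thus contributes at most
$$C\omega(\Lambda)\big\|(\Lambda|\rho|)^{1/2}c\big\|,$$
with the norm taken over that subregion.

On the spectrum of $F$ we have $|\eta^2+\rho^2|\sim\lambda m$. So $B\lesssim\lambda m$. By the factorization, $\eta$ lies in a set of measure $O(\min(\lambda m/|\rho|,(\lambda m)^{1/2}))$. Cauchy–Schwarz gives
$$(\Lambda|\rho|)^{1/2}|c|\lesssim m^{-1/2}\min\Big(1,\frac{|\rho|^2}{\lambda m}\Big)^{1/4}a.$$
Where $\rho_1\ge|\rho_2|$, we have $|\rho|^2\sim B$, so the sum over $B$ is geometric. Where $\rho_1<|\rho_2|$, we have $\operatorname{Re}\rho^2<0$, hence $|\tau|\sim\Lambda$ and $B\sim|\operatorname{Im}\rho^2|\sim\nu\Lambda^3$. Only $O(1)$ values of $B$ occur there.

Summing over $\Lambda$ by (2.3) proves (4.3). ∎

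**Proposition 7.** *Let $F\in N$ and $\beta\in S$ be vector fields, and let $h\in S$ with $h_t\in D$. Assume that*
$$h_t=\operatorname{div}\beta,\qquad h|_\Gamma=\beta_d|_\Gamma=0.\tag{4.5}$$
*Then there is $\xi\in Z_0$ such that $L\xi-F$ is curl-free and $\operatorname{div}\xi=h$ in $y>0$, and*
$$\|\xi\|_Z\lesssim\|(F,h,\beta)\|_*:=\|F\|_N+\|(h,\beta)\|_S+\|h_t\|_D.$$

*Proof.* Normalize $\|(F,h,\beta)\|_*=1$. Put $b=\nabla\Delta^{-1}h$. Since $b_t=\nabla\Delta^{-1}\operatorname{div}\beta$, we have $\|b\|_Z\lesssim1$. The field $\tilde F=\mathbb PF+Lb$ is bounded in $N$, differs from $F$ by a gradient, and has divergence $Lh$.

Primes denote tangential components. Let $R$ have symbol $ik/|k|$, so that $\operatorname{div}'R=-|\nabla'|$. By Proposition 6, choose $w\in Z_0$ with $\|w\|_Z\lesssim1$ and $Lw=\tilde F'+R\tilde F_d$ in $y>0$. Set
$$v=(\partial_y+|\nabla'|)^{-1}(\operatorname{div}b-\operatorname{div}'w),\qquad g=v|_\Gamma,\qquad e=\vartheta(y|\nabla'|)g,$$
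$$\xi_d=v-e,\qquad \xi'=w-R\xi_d.$$
Then $\xi|_\Gamma=0$, and $\operatorname{div}\xi=h$ in $y>0$. There the field $E=L\xi-\tilde F$ satisfies $E'=-RE_d$ and $\operatorname{div}E=0$. Hence $(\partial_y+|\nabla'|)E_d=0$, and these identities make $E$ curl-free.

Since $|i\eta+|k||=|\zeta|$, Lemma 1(a) gives $\|v\|_Z\lesssim1$. It remains to bound $e$. Let $\|\cdot\|_\Lambda$ be the $L^2$ norm on $|(\tau,k)|\sim\Lambda$. By (2.6) and the rapid decay of $\hat\vartheta$,
$$\|e\|_Z\lesssim\sum_\Lambda\omega(\Lambda)\Big(\Lambda^{3/2}\big\||k|^{-1/2}\hat g\big\|_\Lambda+\nu\Lambda^{-1/2}\big\|\tau|k|^{3/2}\hat g\big\|_\Lambda\Big).\tag{4.6}$$
Only frequencies $\lambda\gtrsim\Lambda$ contribute to a trace at frequency $\Lambda$. For the second term, Cauchy–Schwarz gives
$$|k|^{3/2}\Big|\int\hat v_\lambda\,d\eta\Big|\lesssim(\Lambda/\lambda)^{3/2}\big\||\zeta|^2\hat v_\lambda\big\|_{L^2_\eta}.$$
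So its sum is bounded by $C\|\nabla v_t\|_D$. We split the first term into two regions.

*The region $|k|\ge|\tau|/4$.* Since $h$ and $w$ vanish on $\Gamma$, we have $|\nabla'|g=-\partial_yv|_\Gamma$. By (2.2), the first term in the parentheses of (4.6) is $\lesssim\sum_{\lambda\gtrsim\Lambda}\lambda\|v_\lambda\|_{S_\lambda}$.

*The region $|k|<|\tau|/4$.* By (4.5), $g_t=(v_t-\beta_d)|_\Gamma$ and
$$(\partial_y+|\nabla'|)(v_t-\beta_d)=|\nabla'|\Theta,\qquad \Theta=R\cdot(\beta'-w_t)-\beta_d,\qquad \|\Theta\|_S\lesssim1.$$
Consequently
$$\Lambda|k|^{-1/2}|\hat g|\lesssim\sum_{\lambda\gtrsim\Lambda}\Big|\int\frac{|k|^{1/2}}{i\eta+|k|}\hat\Theta_\lambda\,d\eta\Big|.$$
Split each integral at $|\eta|=c_0\lambda$, with $c_0$ small. For $|\eta|\ge c_0\lambda$, the multiplier is $\lambda^{-3/2}\eta$ times a bounded spatial symbol, and we use the trace bound (2.2). For $|\eta|<c_0\lambda$, we have $\mathfrak m\sim\lambda$. There we use Lemma 1(c), Cauchy–Schwarz and $\int|k||\zeta|^{-2}d\eta\lesssim1$. Both parts have $L^2_{\tau,k}$ norm $\lesssim\lambda^{-1/2}\|\Theta_\lambda\|_{S_\lambda}$. So the first term is $\lesssim\sum_{\lambda\gtrsim\Lambda}\|\Theta_\lambda\|_{S_\lambda}$.

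Summing by (2.3) gives $\|e\|_Z\lesssim1$. ∎

Write $\Omega_T=(-\infty,T)\times\Omega$, where $T\le\infty$.

**Lemma 8.** *If $\xi\in Z_0$, and $L\xi$ is curl-free and $\operatorname{div}\xi=0$ in $\Omega_T$, then $\xi=0$ in $\Omega_T$.*

*Proof.* Let $u=\xi_t$. For almost every $t<T$, the field $Lu\in L^2(\Omega)$ is curl-free, and $u_t\in H^1_0(\Omega)$ is divergence-free. They are orthogonal, so
$$\tfrac12\tfrac d{dt}\|\partial u\|_{L^2(\Omega)}^2=-\nu\|\nabla u_t\|_{L^2(\Omega)}^2.$$
This energy tends to $0$ as $t\to-\infty$, so it vanishes. The boundary condition gives $u=0$. Since $\nabla\xi\to0$ as $t\to-\infty$, it follows that $\xi=0$. ∎

## 5. Proof of the theorem

### 5.1. A fixed point on the whole time axis

A *source* is a triple $\mathbf f=(f,h_0,\beta_0)$ with finite norm $\|\mathbf f\|_*$, where $(h_0,\beta_0)$ satisfies (4.5). We consider, in $y>0$, the problem
$$(I+G)^T\big(H_\nu(\xi)-f\big)\ \text{ is curl-free},\qquad \det(I+G)=1+h_0.\tag{5.1}$$
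The term $h_0$ will only be used for $t<0$, to produce the initial data. Let $\mathcal Z$ be the space of restrictions of $Z_0$ to $y>0$, with the quotient norm.

**Proposition 9.** *For each $s\ge2$ there are $\epsilon,r>0$, independent of $\nu\in(0,1]$, with the following property. If $\|\mathbf f\|_*\le\epsilon$, then (5.1) has a solution $\Sigma_\nu\mathbf f\in\mathcal Z$. For two such sources,*
$$\|\Sigma_\nu\mathbf f\|_{\mathcal Z}\lesssim\|\mathbf f\|_*,\qquad \|\Sigma_\nu\mathbf f-\Sigma_\nu\tilde{\mathbf f}\|_{\mathcal Z}\lesssim\|\mathbf f-\tilde{\mathbf f}\|_*.\tag{5.2}$$
*Moreover:*

**(U)** *If $\|\xi\|_{\mathcal Z}\le r$ and $\xi$ solves (5.1) in $\Omega_T$, then $\xi=\Sigma_\nu\mathbf f$ in $\Omega_T$.*

*Proof.* For $\xi\in Z_0$, write
$$\det(I+G)=1+\operatorname{div}\xi+J(\xi),\qquad A\xi_t=\xi_t+B(\xi).$$
Piola's identity gives $J_t=\operatorname{div}B$. By Cramer's rule, $J$ and $B$ are linear combinations of minors of $\partial\xi$ of orders $2$ and $3$. They vanish on $\Gamma$, where $\partial\xi$ has rank at most one.

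Minors of order $2$ are bounded in $S$ by (A). A minor of order $3$ is a coefficient of a space-time form $du\wedge dv\wedge dw$. The closed form $dv\wedge dw$ equals $d\sigma$, where
$$\sigma_j=\sum_{i=0}^d\Delta_{t,x}^{-1}\partial_iQ_{ij}(v,w).$$
By Lemma 1(a) and (A), $\|\partial\sigma\|_S\lesssim\|\partial v\|_S\|\partial w\|_S$. The minor is a sum of null forms $Q(u,\sigma_j)$, so (A) applies again.

By (C), $J_t$ and $(AA^T-I)\nabla\xi_t$ lie in $D$. By Lemma 2, $H_\nu(\xi)\in N$. Let $\mathcal T\xi$ be the solution given by Proposition 7 for
$$F=f+\nu\operatorname{div}\big((AA^T-I)\nabla\xi_t\big)-\mathbb P\big[G^T(H_\nu(\xi)-f)\big],$$
$$h=h_0-J(\xi),\qquad \beta=\beta_0-B(\xi).$$
The last term of $F$ is bounded by (B).

Both $\operatorname{curl}F$ and $h$ are local expressions. By Lemma 8, $\mathcal T\xi|_{\Omega_T}$ therefore depends only on $\xi|_{\Omega_T}$. In particular, $\mathcal T$ is well defined on $\mathcal Z$. All the estimates just used are multilinear. Choosing nearly optimal extensions of $\xi$ and of $\tilde\xi-\xi$, we get, on the unit ball of $\mathcal Z$,
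$$\|\mathcal T\xi\|_{\mathcal Z}\lesssim\|\mathbf f\|_*+\|\xi\|_{\mathcal Z}^2,$$
$$\|\mathcal T\xi-\mathcal T\tilde\xi\|_{\mathcal Z}\lesssim\big(\|\mathbf f\|_*+\|\xi\|_{\mathcal Z}+\|\tilde\xi\|_{\mathcal Z}\big)\|\xi-\tilde\xi\|_{\mathcal Z}.$$
The map is also uniformly Lipschitz in $\mathbf f$. The contraction principle gives a fixed point satisfying (5.2), and this fixed point solves (5.1).

In the situation of (U), Lemma 8 shows that all iterates $\mathcal T^j\xi$ agree with $\xi$ in $\Omega_T$. They converge to $\Sigma_\nu\mathbf f$. ∎

We use Proposition 9 with $s=n-3\ge5$ for bounds, and with $s=2$ for differences. By (U), the two solutions coincide.

In the next two subsections, $\mathbf f$ is a fixed source that vanishes for $t\le-1$ and satisfies $\|\mathbf f\|_{W^n}\lesssim\delta$. Put $\xi^\nu=\Sigma_\nu\mathbf f$. By (U), $\xi^\nu=0$ for $t\le-1$. By (2.4) and (2.5), in $y>0$,
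$$\|\partial\xi^\nu\|_{L^\infty\cap L^4_tL^\infty_x}+\sum_{1\le|\alpha|\le n-3}\|\partial^\alpha\partial\xi^\nu\|_{L^\infty_tL^2_x}\lesssim\delta.\tag{5.3}$$

### 5.2. Dependence on the viscosity

Let $\nu/2\le\nu'\le\nu$. The norms defined with $\nu$ and with $\nu'$ are uniformly equivalent. Let $T\ge0$. Choose a smooth cutoff $\chi_T(t)$ with uniformly bounded derivatives, equal to $1$ on $[-1,T]$ and supported in $[-2,T+1]$.

In $\Omega_T$, the function $\xi^\nu$ solves (5.1) with viscosity $\nu'$ and the additional force
$$e_T=(\nu-\nu')\chi_T\operatorname{div}(AA^T\nabla\xi_t^\nu).$$
Applying (2.4) with $s\ge5$ to an extension of $\xi^\nu$ gives $\|e_T\|_{W^3}\lesssim\delta(\nu-\nu')(1+T)$. If $\nu(1+T)\le1$, then (2.5), (U) and (5.2) with $s=2$ yield
$$\|\partial\xi^\nu-\partial\xi^{\nu'}\|_{L^\infty(\Omega_T)}\lesssim\delta(\nu-\nu')(1+T).$$
Summing over dyadic ranges of viscosity shows that $\xi^\nu$ has a limit $\xi^0=:\Sigma_0\mathbf f$, with
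$$\|\partial\xi^\nu-\partial\xi^0\|_{L^\infty(\Omega_T)}\lesssim\delta\nu(1+T).\tag{5.4}$$
The limit satisfies (5.3), so (5.4) also holds when $\nu(1+T)>1$. By interpolation, derivatives of $\xi^\nu$ up to order three converge locally uniformly. Hence $\xi^0$ solves (5.1) with $\nu=0$.

### 5.3. Decay, uniformly in the viscosity

Let $\nu>0$, $U=\partial\xi^\nu$ and $1\le\theta\le2$. The function $\theta^{-1}\xi^\nu(\theta z)$ has $\mathcal Z$ norm $O(\delta)$. It solves (5.1) with viscosity $\nu/\theta$ and source $\mathbf f_\theta=(\theta f,h_0,\beta_0)(\theta z)$.

Equivalently, it solves (5.1) with viscosity $\nu$ and an additional force. By (C) and (2.6), this force has $N$ norm $O((\theta-1)\delta)$. Thus (U) and (5.2) give, in $y>0$,
$$\|U(\theta\,\cdot)-U\|_{L^\infty\cap L^4_tL^\infty_x}\lesssim\varpi(\theta):=(\theta-1)\delta+\|\mathbf f_\theta-\mathbf f\|_{W^5}.\tag{5.5}$$
Average over $\theta\in[1,1+\epsilon]$ and use (5.3). For $t>0$ and $0<\epsilon\le1$ we find
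$$\|U(t)\|_{L^\infty(\Omega)}\lesssim\sup_{1\le\theta\le1+\epsilon}\varpi(\theta)+\delta(\epsilon t)^{-1/4}.$$
Dilations act continuously on $W^5$, so $\varpi(\theta)\to0$ as $\theta\to1$. The bound passes to $\nu=0$ by (5.4). Therefore
$$\lim_{t\to\infty}\ \sup_{0\le\nu\le1}\|\partial\xi^\nu(t)\|_{L^\infty(\Omega)}=0.\tag{5.6}$$

Suppose in addition that $\|z\cdot\partial\mathbf f\|_{W^5}\lesssim\delta+\delta^*$. Then $\varpi(\theta)\lesssim(\theta-1)(\delta+\delta^*)$. By (5.5) and Fatou's lemma, $\|z\cdot\partial U\|_{L^4_tL^\infty_x}\lesssim\delta+\delta^*$. Hence
$$|U(t,x)|\le\int_1^2\big(|U|+|z\cdot\partial U|\big)(\theta t,\theta x)\,d\theta\lesssim(\delta+\delta^*)t^{-1/4}.\tag{5.7}$$
This bound also passes to $\nu=0$.

### 5.4. Initial data

Let $\mathcal I$ be $\nu$-compatible, with $\nu\in[0,1]$. Choose $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Put
$$\bar\xi=\chi(t)\sum_{j\le n+1}\frac{t^j}{j!}\xi_j,\qquad \bar\pi=\chi(t)\sum_{j\le n-1}\frac{t^j}{j!}\pi_j,$$
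$$\bar f=H_\nu(\bar\xi)+(I+\bar G)^{-T}\nabla\bar\pi,\qquad \bar h=\det(I+\bar G)-1,\qquad \bar\beta=\bar A\bar\xi_t.$$
Then $\bar h_t=\operatorname{div}\bar\beta$ and $\bar\beta|_\Gamma=0$. On $\Gamma$, the function $\bar h=\partial_y\bar\xi_d$ is $\chi$ times a polynomial in $t$ of degree at most $n+1$. It vanishes by compatibility.

Let $\tilde\beta$ be $\chi$ times the Taylor polynomial of $\bar\beta$ of degree $n-1$ at $t=0$. It is divergence-free and vanishes on $\Gamma$. Define
$$\mathbf f=(\bar f,\bar h,\bar\beta)\ \text{ for }t<0,\qquad \mathbf f=(f,0,\tilde\beta)\ \text{ for }t>0.$$
Time derivatives of order less than $n$ match at $t=0$.

To extend to $y<0$, choose $c_1,\dots,c_{n+2}$ with $\sum_jc_j(-j)^l=1$ for $-1\le l\le n$. Extend the last component of $\beta_0$ by $g\mapsto-\sum_jj^{-1}c_j\,g(t,x',-jy)$, and all other components by $g\mapsto\sum_jc_j\,g(t,x',-jy)$. This preserves (4.5). The Sobolev product estimates give
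$$\|\mathbf f\|_{W^n}\lesssim\|\mathcal I\|,\qquad \|\mathbf f^\nu-\mathbf f^0\|_{W^n}\lesssim\|\mathcal I^\nu-\mathcal I^0\|+\delta\nu,\tag{5.8}$$
where $\mathbf f^\nu$ is built from $\mathcal I^\nu$. Under the hypothesis of (iv), they also give $\|z\cdot\partial\mathbf f^0\|_{W^5}\lesssim\delta+\delta^*$.

If $\nu>0$, then $\Sigma_\nu\mathbf f=\bar\xi$ for $t<0$, by (U). If $\nu=0$, then for $t<0$ the function $\bar\xi$ solves (5.1) with viscosity $\epsilon$ and a source $\mathbf f+O(\epsilon)$. Using (U) and (5.2), and letting $\epsilon\to0$, we reach the same conclusion.

Thus $\xi=\Sigma_\nu\mathbf f$ solves (1.2) for $t\ge0$ with the prescribed data. Since $\nabla\xi$ is small and $\xi|_\Gamma=0$, the map $x+\xi$ is a diffeomorphism of $\Omega$.

### 5.5. Conclusion

**Part (i).** The bounds with $|\alpha|\ge1$ are (5.3). Since $U(-1)=0$, they imply $U(t)\in L^2(\Omega)$. For $t\ge0$ we have $\operatorname{div}(A\xi_t)=0$, so the energy inequality
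$$\tfrac12\tfrac d{dt}\|U\|^2_{L^2(\Omega)}\le\int_\Omega f\cdot\xi_t$$
holds. It gives the bound for $\alpha=0$.

For uniqueness, write two solutions in the form (1.1), and let $a_1,a_2$ be their inverse flow maps. Consider
$$\mathcal E=\|u_1-u_2\|^2+\|\mathsf F_1-\mathsf F_2\|^2+\|a_1-a_2\|^2.$$
In the energy identity for the differences, the pressure drops out and the viscous term has a good sign. The two elastic terms containing derivatives of the differences cancel, because the columns of $\mathsf F_1$ are divergence-free and $u_1-u_2$ vanishes on the wall. The remaining terms are bounded using the Lipschitz norms of $u_i,\mathsf F_i,a_i$ and $f$. Hence $\mathcal E'\le C_T\mathcal E$ on each $[0,T]$, and $\mathcal E=0$.

**Parts (ii)–(iv).** By (5.2) and (5.8),
$$\|U^\nu-\partial\Sigma_\nu\mathbf f^0\|_{L^\infty(\mathbb R_+\times\Omega)}\lesssim\|\mathcal I^\nu-\mathcal I^0\|+\delta\nu.$$
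It remains to compare $\Sigma_\nu\mathbf f^0$ with $\Sigma_0\mathbf f^0$. Estimate (5.4) gives (ii).

For (iii), use (5.4) for $t\le T$ and (5.6) for $t\ge T$. Let $\nu\to0$ and then $T\to\infty$. The Eulerian statement follows in the same way. Indeed, the flow maps converge uniformly on $[0,T]\times\Omega$, the fields are uniformly Lipschitz, and the $L^\infty$ norms in (5.6) do not depend on the coordinates.

For (iv), use (5.4) for $t\le\nu^{-4/5}$ and (5.7) for $t\ge\nu^{-4/5}$. ∎
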